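\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\de}{\delta}
\newcommand{\ph}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{\partial}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
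\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\numberwithin{equation}{section}

\title[Polynomial ergodicity of the critical dynamic $\Phi^4$ model]{Polynomial ergodicity of the critical dynamic $\Phi^4$ model in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at its critical point, the dynamic $\Phi^4$ model in the plane forgets its initial condition at a polynomial rate. The log-Sobolev constant of the critical $\Phi^4_2$ measure on a torus of side $L$ lies between two positive powers of $L$, and correlations decay at least like a power of the distance. The proofs rest on a crossing estimate that holds at all large scales, uniformly in the ultraviolet cutoff.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of the equation
\begin{equation}\label{e:X}
\left\{
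\begin{array}{l}
\dr_t X=\Delta X-X^{:3:}+aX+\sqrt2\,\xi\qquad\text{on }\R_+\times\R^2,\\
X(0,\cdot)=X_0,
\end{array}\right.
\end{equation}
when the parameter $a$ takes its critical value. The noise $\xi$ is white in space and time, and $X^{:3:}$ is the Wick cube. Mourrat and Weber \cite{MW}, extending work of Da Prato and Debussche on the torus \cite{DD}, proved that \eqref{e:X} has a unique global solution for every $a\in\R$ and every $X_0$ in a weighted Besov space of slightly negative regularity.

Parisi and Wu \cite{PW} introduced \eqref{e:X} in order to sample the Euclidean field theory with formal density
\begin{equation}\label{e:formal}
\exp\Big(-\int\Big[\frac12|\nabla X|^2+\frac14X^{:4:}-\frac a2X^{:2:}\Big]\Big).
\end{equation}
For this purpose one must know that solutions converge to equilibrium, and how fast. The theory \eqref{e:formal} has a phase transition \cite{GJS} at a finite value $a_c$. At that point it is expected to be massless and to look, at large distances, like the critical Ising model rather than like a free field. No small parameter is available there.

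On a fixed torus, Tsatsoulis and Weber \cite{TW} obtained exponential ergodicity for every $a$. Bauerschmidt and Dagallier \cite{BD} proved a log-Sobolev inequality whose constant is controlled by the susceptibility, and is therefore uniform in the volume for $a<a_c$. From it Bauerschmidt, Dagallier and Weber \cite{BDW} deduced that \eqref{e:X} is exponentially ergodic for every $a<a_c$. In three dimensions, ergodicity was shown by Duch, Hairer, Yi and Zhao \cite{DHYZ} at weak coupling, and by Peroni and Weber \cite{PeW} whenever the susceptibility is finite. These infinite-volume results all exclude the critical point, where the susceptibility diverges. On a fixed lattice, the phase transition of the $\ph^4$ model is known to be sharp (see \cite{PV} and its references) and, in dimension at least three, continuous \cite{GPPS1}. To our knowledge, no power-law upper bound has been obtained at $a_c$ for the correlations of \eqref{e:formal} or for the relaxation of \eqref{e:X}. We prove both.

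For the planar Ising model, polynomial mixing at criticality is a theorem of Lubetzky and Sly \cite{LS}. They reduce the problem to an estimate of Russo--Seymour--Welsh type, which says that the influence of boundary conditions drops by a constant factor at each scale. That estimate was derived from an exactly holomorphic observable \cite{DHN}. A softer route, due to Duminil-Copin and Tassion \cite{DT}, uses the fact that an open circuit of the random-cluster representation acts as the strongest possible boundary condition. Neither tool is available for \eqref{e:formal}: no exact solution is known, and the field is unbounded, with a variance that diverges when the cutoff is removed.

We keep the reduction of \cite{LS} and prove the crossing estimate differently. The central object is the \emph{effective coupling} $J(h,k)$ that the field transmits between two Ising spins attached to it with strengths $h$ and $k$. An inequality of Ding, Song and Sun \cite{DSS} shows that external fields can only decrease $J$. The replica method of Ellis and Monroe \cite{EM} shows that all second derivatives of $J$ in $h$ are non-positive. This second fact lets us cut a boundary into pieces and replace a random boundary condition by its mean, at the price of a constant factor in $J$. Because the quartic interaction brings the mean of the field down to order one within unit distance, an open circuit turns out to be as strong as the largest boundary condition, again up to a constant factor in $J$.

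The argument then runs as follows. Suppose that the coupling across an annulus of size $\ell$ is very large. An inequality in the spirit of Simon \cite{Sim} forces the susceptibility to grow through the scales below $\ell$. By Lebowitz's inequality this growth produces macroscopic clusters, and the theorem of K\"ohler-Schindler and Tassion \cite{KT} turns them into circuits. The large coupling connects these circuits to each other with high probability. This gives percolation, which is impossible for $a<a_c$.

\subsection{Statement of the main results}

Wick powers are always formed with the counterterm given by the covariance $(1-\Delta)^{-1}$ on $\R^2$, also when we work on a torus. Solutions of \eqref{e:X} are understood as in \cite{MW}, where the factor $\sqrt2$ is scaled out. For an even integer $L\ge8$ and a smooth function $g$ on $\T_L=\R^2/L\Z^2$, let
\[
\nu_{L,g}(\d X)\ \propto\ \exp\Big(-\int_{\T_L}\Big[\frac14X^{:4:}-\frac{a+1}2X^{:2:}-gX\Big]\Big)\,\nu^{\rm free}_L(\d X),
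\]
where $\nu_L^{\rm free}$ is the centred Gaussian measure with covariance $(1-\Delta)^{-1}$. Write $\nu_L=\nu_{L,0}$. As in \cite{BDW}, the susceptibility and the critical point are
\[
\chi_L(a)=L^{-2}\,\nu_L\big[X(\1)^2\big],\qquad a_c=\sup\{a:\ \sup\nolimits_L\chi_L(a)<\infty\}.
\]
It is known that $a_c\in\R$; see \cite[Section~1]{BDW}. We write $Q_r(x)=x+[-r,r]^2$ and $Q_r=Q_r(0)$. In the three theorems below, $c>0$ and $C<\infty$ are absolute constants.

\begin{thm}[Polynomial ergodicity in the plane]\label{t:main}
Let $a=a_c$. Let $X$ and $X'$ be solutions of \eqref{e:X} with the same noise and arbitrary initial conditions. For every $t\ge1$ and $x\in\R^2$,
\[
\E\|X_t-X'_t\|_{L^\infty(Q_1(x))}\le Ct^{-c}.
\]
In particular, \eqref{e:X} has exactly one invariant probability measure.
\end{thm}

Let $\Gamma_L(g)$ be the smallest constant such that
\[
\Ent_{\nu_{L,g}}(F^2)\le2\,\Gamma_L(g)\,\nu_{L,g}\big[\|\mathrm DF\|_{L^2(\T_L)}^2\big]
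\]
for all smooth bounded cylinder functions $F$, where $\mathrm D$ is the $L^2$ gradient.

\begin{thm}[Critical log-Sobolev inequality]\label{t:lsi}
Let $a=a_c$. For every $L$,
\[
c\sqrt L\le\Gamma_L(0)\le\sup_g\Gamma_L(g)\le L^C.
\]
\end{thm}

\begin{thm}[Critical correlations]\label{t:corr}
Let $a=a_c$. If $f$ is smooth and supported in $Q_1$, with $0\le f\le1$, and if $4\le|x|\le L/2$, then
\[
0\le\nu_L\big[X(f)\,X(f(\cdot-x))\big]\le C|x|^{-c}.
\]
In the opposite direction, $\chi_L(a_c)\ge c\sqrt L$.
\end{thm}

\begin{rem}
For every $a$, the measures $\nu_L$ are tight and their limit points are invariant for \eqref{e:X}; see \cite{MW,BDW}. At $a_c$ the whole sequence therefore converges. The limit is Euclidean invariant by uniqueness, and it inherits the power-law bound of Theorem~\ref{t:corr}.
\end{rem}

\begin{rem}
The upper bounds hold uniformly over $a\in[a_c-1,a_c]$, with the same proofs. We do not identify any exponent; the correlations are expected to decay like $|x|^{-1/4}$. Planarity is used in an essential way, and the method does not treat the critical $\Phi^4_3$ model.
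\end{rem}

\subsection{Organisation of the paper}

Sections~\ref{s:coupling} to~\ref{s:crossing} deal with a lattice approximation. Section~\ref{s:coupling} introduces the effective coupling, and Section~\ref{s:clusters} relates it to open circuits. The crossing estimate is Theorem~\ref{t:annulus}. We derive Theorems~\ref{t:lsi} and~\ref{t:corr} from it in Section~\ref{s:torus}, and Theorem~\ref{t:main} in Section~\ref{s:plane}. Appendix~\ref{s:app} contains an a priori bound for the lattice field.

\subsection{Notation}

We use the supremum norm $|\cdot|$ on $\R^2$. The mesh $\de$ is a negative power of $2$, and lengths are measured in continuum units. We put
\[
\La_r(x)=Q_r(x)\cap\de\Z^2,\qquad\La_r=\La_r(0),\qquad A(s,r)=\La_r\setminus\La_s.
\]
Nearest neighbours are denoted by $x\sim y$, and $\mathsf Lf(x)=\sum_{y\sim x}(f(y)-f(x))$. A \emph{domain} is a finite subset of $\de\Z^2$, or a subset of a discrete torus $\T_L^\de=\de\Z^2/L\Z^2$.

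From now on $a\in[a_c-1,a_c]$. Constants $c,C$ may change from line to line, and never depend on $a$, $\de$, or the scales and domains under consideration. Unless stated otherwise, all lengths in a statement are bounded by an arbitrary fixed number, and $\de$ is small in terms of that number. The symbol $o(1)$ refers to the limit $\de\to0$ with that number fixed.

\section{The effective coupling}\label{s:coupling}

In this section we define the coupling $J$ and establish the rules for manipulating it. Only the a priori bound depends on the dimension.

\subsection{The lattice model}

Let $c_\de\asymp\log(1/\de)$ be the variance at a point of the free field of mass one on $\de\Z^2$, and set
\[
b=a+3c_\de,\qquad U(u)=2u^2+\de^2\big(\tfrac14u^4-\tfrac b2u^2\big).
\]
For a domain $D$ and a \emph{field} $h\in\R^D$, define the probability measure
\[
\mu_{D,h}(\d\ph)=\exp\Big(\sum_{\{x\sim y\}\subseteq D}\ph_x\ph_y+\sum_{x\in D}\big(h_x\ph_x-U(\ph_x)\big)-F_D(h)\Big)\d\ph.
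\]
The normalisation $F_D$ is an even function of $h$. Expectations are written $\av\cdot_{D,h}$, and $h$ is omitted when it is zero. Prescribing values $\psi$ on a set $W$ outside $D$ amounts to applying the field $(\dr\psi)_x=\sum_{y\in W,\,y\sim x}\psi_y$. The magnetisation of a set $V$ is $M(V)=\de^2\sum_{x\in V}\ph_x$, with $\ph=0$ off $D$.

On $\T_L^\de$ with $h=\de^2g$, the averages of $\ph$ against smooth functions converge in law, together with all exponential moments, to those of $\nu_{L,g}$ \cite{GRS,GJ}.

We use the following correlation inequalities.
\begin{itemize}
\item \emph{Griffiths.} For $h\ge0$, monomials have non-negative expectations and covariances. Their expectations increase with $h$, $D$ and $a$.
\item \emph{FKG.} For every $h$, the measure $\mu_{D,h}$ is positively associated, and it increases stochastically with $h$.
\item \emph{Lebowitz.} For $h=0$, fourth cumulants are non-positive.
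\item \emph{Ding--Song--Sun} \cite{DSS}. For every $h\in\R^D$, whatever its signs,
\begin{equation}\label{e:DSS}
\Cov_{D,h}(\ph_x,\ph_y)\le\av{\ph_x\ph_y}_D.
\end{equation}
\end{itemize}
They pass from Ising ferromagnets on general graphs to $\mu_{D,h}$ through the approximation of Simon and Griffiths \cite{SG}, as in \cite{BD}. For the same reason, they remain true when additional $\pm1$ spins are coupled ferromagnetically to $\ph$.

Set $\Theta=\de^{-1/10}$. This number will play the role of the largest possible value of $|\ph|$. We call a field \emph{moderate} if $0\le h\le4\Theta$. The next lemma is proved in Appendix~\ref{s:app}.

\begin{lem}[A priori bounds]\label{l:apriori}
Let $D$ be a domain and let $h$ be moderate.
\begin{enumerate}
\item We have $\av{\ph_x^2}_D\le c_\de+C$, and $\av{M(\La_s)^2}_D\le Cs^3$ for $\de\le s\le1/2$.
\item If $h$ vanishes on $\La_2(x)$, then $\av{\ph_x}_{D,h}\le C$.
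\item With $\mu_{D,h}$-probability $1-o(1)$, we have $|\ph_x|\le\Theta$ at every such site $x$.
\end{enumerate}
\end{lem}

\subsection{Concavity}

\begin{defi}
For fields $h,k\ge0$ and $g\in\R^D$, let
\[
J_D^g(h,k)=\frac14\sum_{\sigma,\sigma'=\pm1}\sigma\sigma'F_D(g+\sigma h+\sigma'k).
\]
The \emph{effective coupling} is $J_D(h,k)=J^0_D(h,k)=\frac12\big(F_D(h+k)-F_D(h-k)\big)$.
\end{defi}

\begin{prop}[Properties of the coupling]\label{p:J}\leavevmode
\begin{enumerate}
\item $J_D(h,k)$ is symmetric in $h,k$, and non-decreasing in $h$, $k$ and $D$.
\item For every $g$, we have $0\le J^g_D(h,k)\le J_D(h,k)$.
\item On $\{h\ge0\}$, all second partial derivatives of $h\mapsto J_D(h,k)$ are non-positive. In particular,
\begin{equation}\label{e:subadd}
J_D(h+h',k)\le J_D(h,k)+J_D(h',k).
\end{equation}
\item Let $e,k\ge0$ be deterministic, let $h\ge0$ be random, and let $\la\ge0$. Then
\begin{align}
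\E h\le\la e\quad&\Longrightarrow\quad\E J_D(h,k)\le(1+\la)J_D(e,k),\label{e:upper}\\
h\le e\text{ and }\E h\ge\la e\quad&\Longrightarrow\quad\E J_D(h,k)\ge\la J_D(e,k).\label{e:lower}
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
Add to $\mu_{D,g}$ two spins $\sigma,\sigma'\in\{\pm1\}$ with the weight $\exp\sum_x(\sigma h_x+\sigma'k_x)\ph_x$. Their marginal law is proportional to $\exp(J^g_D\sigma\sigma'+\beta\sigma+\beta'\sigma')$ for some $\beta,\beta'$, which vanish if $g=0$. Thus $\tanh J_D=\av{\sigma\sigma'}$ at $g=0$, and (1) follows from Griffiths' inequalities. For general $g$, apply the fields $-\beta,-\beta'$ to the two spins. Their covariance becomes $\tanh J_D^g$, so (2) follows from FKG and \eqref{e:DSS}.

For (3), we must show that
\begin{equation}\label{e:EM}
\Cov_{D,h+k}(\ph_x,\ph_y)\le\Cov_{D,h-k}(\ph_x,\ph_y).
\end{equation}
Take independent copies $\ph^1,\ph^2$ with field $h+k$ and $\ph^3,\ph^4$ with field $h-k$. Make the orthogonal change of variables of \cite{EM}:
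\begin{align*}
2\psi^0&=\ph^1+\ph^2+\ph^3+\ph^4,&2\psi^1&=\ph^1+\ph^2-\ph^3-\ph^4,\\
2\psi^2&=\ph^1-\ph^2+\ph^3-\ph^4,&2\psi^3&=-\ph^1+\ph^2+\ph^3-\ph^4.
\end{align*}
The quadratic terms keep their form, and the field terms become $2h\psi^0+2k\psi^1$. At each site, $\sum_i(\ph^i)^4$ equals $-6\psi^0\psi^1\psi^2\psi^3$ plus a polynomial that is even in each variable. The joint density is therefore a function that is even in each variable, multiplied by the exponential of a polynomial with non-negative coefficients. Expanding this exponential shows that every monomial in the $\psi^i_x$ has non-negative expectation. Since $\ph^1-\ph^2=\psi^2-\psi^3$ and $\ph^3-\ph^4=\psi^2+\psi^3$, the right side of \eqref{e:EM} minus the left side is $\E[\psi^2_x\psi^3_y+\psi^3_x\psi^2_y]\ge0$.

Write $J=J_D(\cdot,k)$. We now know that $J(0)=0$, and that $\nabla J$ is non-negative and non-increasing. This gives \eqref{e:subadd}. It also gives
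\[
J(h)\le J(e+h)\le J(e)+h\cdot\nabla J(e),\qquad e\cdot\nabla J(e)\le J(e),
\]
whence \eqref{e:upper}. Finally, let $w=\int_0^1\nabla J(te)\,\d t$. If $h\le e$, then $J(h)\ge h\cdot w$, with equality for $h=e$. This proves \eqref{e:lower}.
\end{proof}

\subsection{Screening}

A large field can be replaced by the boundary value $1$ on any separating set that keeps a fixed distance from it.

\begin{prop}[Screening]\label{p:screen}
Let $D$ be the disjoint union of $D^0$, $W$ and $D^1$, with no edge between $D^0$ and $D^1$. Let $h$ and $k$ be moderate fields supported in $D^0$ and $D^1$ respectively, at distance more than $2$ from $W$. Then
\[
J_D(h,k)\le CJ_{D^1}(\dr\1_W,k).
\]
\end{prop}

\begin{proof}
For $\psi\in\R^W$, let $H(\psi)=F_{D^1}(\dr\psi+k)-F_{D^1}(\dr\psi-k)$. This is an odd function, and
\[
e^{-2J_D(h,k)}=\big\langle e^{-H(\ph_W)}\big\rangle_{D,h+k}.
\]
Let $\psi^+\ge\psi^-$ be a monotone coupling of the laws of $\ph_W$ under $\mu_{D,h+k}$ and $\mu_{D,-h-k}$. By Jensen's inequality and symmetry,
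\[
4J_D(h,k)\le\E\big[H(\psi^+)-H(\psi^-)\big]=4\,\E J^g_{D^1}\big(\tfrac12\dr(\psi^+-\psi^-),k\big),
\]
where $g=\frac12\dr(\psi^++\psi^-)$. Proposition~\ref{p:J}(2) lets us replace $g$ by $0$. On $W$ we have $\frac12\E[\psi^+-\psi^-]=\av\ph_{D,h+k}\le C$ by Lemma~\ref{l:apriori}. We conclude with \eqref{e:upper}.
\end{proof}

The coupling across an annulus is
\[
j(s,r)=J_{A(s,r)}\big(\Theta\,\dr\1_{\La_s},\ \Theta\,\dr\1_{\La_r^c}\big).
\]
We apply Proposition~\ref{p:screen} to the outermost layer of $\La_s(x)$, and then to the layer just outside $\La_r(x)$, to obtain the following.

\begin{cor}[Comparison with an annulus]\label{c:screen}
Let $r\ge s+3$. If $h,k$ are moderate, $h$ is supported in $\La_{s-3}(x)$, and $k$ vanishes on $\La_{r+3}(x)$, then $J_D(h,k)\le Cj(s,r)$. On a torus we assume that $2r+8\le L$.
\end{cor}

\section{Random clusters and open circuits}\label{s:clusters}

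The purpose of this section is Proposition~\ref{p:circuits}, which says that two open circuits are coupled at least as strongly, up to a constant factor, as any moderate fields that they enclose.

\subsection{The representation}

We recall the random-cluster representation of the $\ph^4$ model, for which see \cite{GPPS2}. Besides the sites of a domain, the graph may contain \emph{Ising vertices}, whose spins take the values $\pm1$. Each edge $e$ has a coupling $K_e\ge0$, equal to $1$ for lattice edges. Given the spins, open each edge $e=xy$ independently with probability $1-\exp(-2K_e(\ph_x\ph_y)_+)$. Let $\omega$ be the set of open edges and let $\rho=|\ph|$ be the \emph{amplitudes}. The law of the \emph{configuration} $(\rho,\omega)$ is proportional to
\begin{equation}\label{e:RC}
2^{\#\{\text{clusters}\}}\prod_{xy\in\omega}2\sinh(K_{xy}\rho_x\rho_y)\prod_{xy\notin\omega}e^{-K_{xy}\rho_x\rho_y}\prod_{\text{sites }x}e^{-U(\rho_x)}\,\d\rho_x.
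\end{equation}
Given the configuration, the clusters carry independent symmetric signs. We denote by $\P_D$ the law \eqref{e:RC} on $D$ without Ising vertices. If two Ising vertices are attached to $D$ with couplings $h$ and $k$, they are connected with probability $\tanh J_D(h,k)$.

\begin{lem}[Monotonicity]\label{l:mono}
The law \eqref{e:RC} is positively associated. It increases stochastically when couplings are increased, sites are added, or Ising vertices are identified.
\end{lem}

\begin{proof}
The density of $\rho$ with respect to a product measure is the Ising partition function with couplings $K_{xy}\rho_x\rho_y$. By Griffiths' inequalities, its logarithm is supermodular in $(\rho,K)$. Hence $\rho$ is positively associated and increasing in $K$. Given $\rho$, the set $\omega$ is an FK-Ising configuration, which is positively associated and increasing in its couplings. Adding a site means switching on its couplings, and identification is the limit of an infinite coupling.
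\end{proof}

Formula \eqref{e:RC} has the following Markov property. Suppose that we reveal the amplitudes on a set $W$, some open edges with both ends in $W$, and some closed edges with at least one end in $W$. Delete the revealed edges, and replace each revealed cluster in $W$ by an Ising vertex, absorbing the known amplitudes into the couplings. The conditional law is then \eqref{e:RC} on the new graph, multiplied by $e^{-K_{xy}\rho_x\rho_y}$ for each revealed closed edge with only one end in $W$. These factors are decreasing, so dropping them gives a stochastic upper bound.

The configuration \emph{off} a set $V$ consists of the amplitudes outside $V$ and the edges with no end in $V$. We often use two consequences of the above.
\begin{itemize}
\item[(M$-$)] Given the configuration off $V$, the law in $V$ dominates $\P_V$.
\item[(M$+$)] If the amplitudes adjacent to $V$ are at most $\Theta$, this conditional law is dominated by the law in which $V^c$ is a single Ising vertex and the boundary edges have coupling $\Theta$.
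\end{itemize}
Say that $A(s,r)$ is \emph{crossed} if an open path joins $\La_s$ to $\La_r^c$. Identifying the inner and outer Ising vertices halves the relative weight of the configurations in which they are not connected. So, in the setting of (M$+$),
\begin{equation}\label{e:cross}
\P\big[A(s,r)\text{ is not crossed}\ \big|\ \text{configuration off }A(s,r)\big]\ge\frac{1-\tanh j(s,r)}{1+\tanh j(s,r)}=e^{-2j(s,r)}.
\end{equation}

\subsection{Amplitudes along a circuit}

Let $S\ge10$. Let $D$ be a domain that contains $\La_{4S}(x)\setminus\La_S(x)$ and is disjoint from the \emph{hole} $\La_S(x)$. Edges with an end in the hole count as closed. Let $\mathcal K$ be the set of faces that can be reached from the hole by crossing closed edges.

Let $\mathcal C_x$ be the event that an open circuit in $\La_{2S}(x)$ surrounds the hole. On this event, the outer boundary of $\mathcal K$ is such a circuit, which we call $\gamma_x$. Let $\mathcal F_x$ be the $\sigma$-algebra generated by $\mathcal K$, the states of the sides of its faces, and the configuration off $\La_{3S}(x)$. Let $\mathcal B_x$ be the event that $\rho\le\Theta$ outside $\La_{3S}(x)$.

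\begin{lem}[Amplitudes are of order one]\label{l:amplitude}
On $\mathcal C_x\cap\mathcal B_x$, every $z\in\gamma_x$ satisfies $\P_D[\rho_z\ge1\mid\mathcal F_x]\ge c$.
\end{lem}

\begin{proof}
A large amplitude on the other side of a closed edge would force $\rho_z$ to be small, so we begin with an upper bound. Let $W$ be the set of sites of $D$ that are corners of faces in $\mathcal K$. It is connected and has diameter at least $1$. Put $u(y)=\E_D[\rho_y\mid\mathcal F_x]$ and $m=\max_Wu$.

\medskip\noindent\emph{Step 1.} We show that $u(y)\le m+C$ if $y\in D\setminus W$ is adjacent to $W$. Let $V=(D\cap\La_{3S}(x))\setminus W$, and condition also on $\rho_W$. By Lemma~\ref{l:mono}, the amplitudes in $V$ are dominated by $|\ph|$ under the measure with boundary values $\rho_W$ on $W$ and $\Theta$ outside $\La_{3S}(x)$. Let $f$ be the mean of $\ph$ under this measure, averaged over $\rho_W$ given $\mathcal F_x$. By \eqref{e:DSS},
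\[
u(y)\le f(y)+\av{\ph_y^2}_V^{1/2}.
\]
Integration by parts gives $\mathsf L\av\ph=\de^2\av{\ph^3-b\ph}$. With the inequalities of Griffiths and Jensen, this yields $\mathsf Lf\ge\de^2(f^3-bf)$ in $V$. Hence $f\le m\vee\Theta$ by the maximum principle, and $\mathsf Lf\ge-\de^2b^{3/2}$.

Run a simple random walk from $y$ until it hits $W$ or is $\de^{-1/2}$ lattice spacings away from $y$. The expected number of steps is at most $C/\de$. By the discrete Beurling estimate \cite{Kes}, the walk avoids $W$ with probability at most $C\de^{1/4}$. Therefore
\[
f(y)\le m+C\de^{1/4}\Theta+C\de b^{3/2}\le m+1.
\]
Similarly, $v=\av{\ph_\cdot\,\ph_y}_V$ vanishes on $W$, and it satisfies $0\le v\le\Theta$ and $\mathsf Lv\ge-\de^2b\Theta-\1_y$. As $y$ is adjacent to $W$, the walk makes at most four visits to $y$ on average. Thus $v(y)\le C$, and the claim follows.

\medskip\noindent\emph{Step 2.} We show that $m\le C$. Given $\omega$ and all other amplitudes, $\rho_z$ has a density
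\begin{equation}\label{e:onesite}
p(r)\ \propto\ e^{-U(r)}\prod_{zy\in\omega}\sinh(r\rho_y)\prod_{zy\notin\omega}e^{-r\rho_y}\qquad(r>0).
\end{equation}
Let $\Sigma=\sum_{zy\in\omega}\rho_y$. Since $t\coth t\le1+t$, we have $r(\log p)'\le-3.9\,r^2+\Sigma r+4$ for small $\de$. The mean of the left side under $p$ is $-1$, so the mean of $r$ is at most $\Sigma/3.9+2$.

If $z\in W$ is incident to a closed side of a face of $\mathcal K$, Step~1 now gives $u(z)\le\frac3{3.9}m+C$. Every face of $\mathcal K$ has a closed side, so any other $z\in W$ has a neighbour of this kind. Consequently $m\le\frac1{3.9}\big(3+\frac3{3.9}\big)m+C$. The coefficient is less than $0.97$, so $m\le C$.

\medskip\noindent\emph{Step 3.} For $z\in\gamma_x$, we have $\sum_{y\sim z}\rho_y\le C$ with conditional probability at least $1/2$. On that event, \eqref{e:onesite} is $e^{-U(r)-Cr}$ times a non-decreasing function. It therefore gives mass at least $c$ to $[1,\infty)$.
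\end{proof}

\begin{prop}[Circuits replace fields]\label{p:circuits}
Let $S\ge10$, and suppose that $\P_{A(S,2S)}[\text{an open circuit surrounds }\La_S]\ge p>0$. Let $|x-y|\ge10S$ and $D\supseteq\La_{4S}(x)\cup\La_{4S}(y)$. Let $h,k$ be moderate fields supported in $\La_{S-3}(x)$ and $\La_{S-3}(y)$ respectively. Put $D^S=D\setminus(\La_S(x)\cup\La_S(y))$.

There is an event $\mathcal S$, determined by the configuration in $\La_{2S}(x)\cup\La_{2S}(y)$, such that
\[
\P_{D^S}[\mathcal S]\ge c_p,\qquad\P_{D^S}\big[\La_{2S}(x)\lr\La_{2S}(y)\ \big|\ \mathcal S\big]\ge\tanh\big(c_pJ_D(h,k)\big),
\]
where $c_p>0$ depends only on $p$.
\end{prop}

\begin{proof}
The event $\mathcal C=\mathcal C_x\cap\mathcal C_y$ has probability at least $p^2$. On it, let $J$ be the effective coupling in the part of $D$ outside both circuits, and put
\[
e=\dr\1_{\gamma_x},\qquad e'=\dr\1_{\gamma_y},\qquad\eta=\dr(\rho\wedge1)_{\gamma_x},\qquad\eta'=\dr(\rho\wedge1)_{\gamma_y}.
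\]
Two applications of Proposition~\ref{p:screen} give $J(e,e')\ge cJ_D(h,k)$, which we may assume to be positive.

The circuits and $\eta'$ are $\mathcal F_x$-measurable. By Lemma~\ref{l:amplitude} and \eqref{e:lower}, we have $\E[J(\eta,\eta')\mid\mathcal F_x]\ge cJ(e,\eta')$ on $\mathcal C\cap\mathcal B_x$. In the same way, $\E[J(e,\eta')\mid\mathcal F_y]\ge cJ(e,e')$ on $\mathcal C\cap\mathcal B_y$. The events $\mathcal B_x$ and $\mathcal B_y$ have probability $1-o(1)$. Hence the random variable $\1_{\mathcal C}J(\eta,\eta')/J(e,e')$, which takes values in $[0,1]$, has mean at least $cp^2$. Let $\mathcal S$ be the event that it exceeds $cp^2/2$; this event has probability at least $cp^2/2$.

Given the configuration on and inside the two circuits, they act as two Ising vertices with couplings at least $\eta$ and $\eta'$. They are thus connected with conditional probability at least $\tanh J(\eta,\eta')$.
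\end{proof}

\section{The crossing estimate}\label{s:crossing}

We come to the main estimate of the paper. By \eqref{e:cross}, it says that an annulus has a fixed chance of not being crossed, even under the strongest boundary condition.

\begin{thm}[Bounded coupling across annuli]\label{t:annulus}
There exist $\ell_0,J_*<\infty$ such that, for all $a\in[a_c-1,a_c)$ and $\ell\ge\ell_0$,
\[
\limsup_{\de\to0}j(\ell,2\ell)\le J_*.
\]
\end{thm}

The assumption $a<a_c$ enters only at the very end of the proof. The next two subsections apply to $a=a_c$ as well.

\subsection{Good scales}

Let $\chi(s)=\av{\ph_0M(\La_s)}_{\La_s}$, a non-decreasing function of $s$. Since $\La_s(x)\subseteq\La_{2s}$ for $x\in\La_s$, Griffiths' inequalities give
\begin{equation}\label{e:varlower}
\av{M(\La_{2s})^2}_{\La_{2s}}\ge\de^2|\La_s|\,\chi(s).
\end{equation}
In particular, $\chi(s)\le Cs$ for $\de\le s\le1/4$, by Lemma~\ref{l:apriori}.

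We also have $\chi(1)\ge c$. To see this, let $f\ge0$ be a fixed smooth bump supported in $Q_{1/4}$. Under $\mu_{\La_{1/2}}$, the Fisher information for shifts in the direction $f$ is
\[
\sum_{x\sim y}(f_x-f_y)^2+\de^2\sum_x\big(3\av{\ph_x^2}-b\big)f_x^2\le C.
\]
By the Cram\'er--Rao inequality, the variance of $\de^2\sum_xf_x\ph_x$ is at least $c$. It is also at most $C\chi(1)$.

We can therefore fix $\kappa\in(0,2^{-10}]$ such that $\chi(1)\ge10\chi(\kappa)$.

\begin{defi}
A scale $s\ge1$ is \emph{good} if $\chi(s/\kappa)\ge10\chi(\kappa s)$.
\end{defi}

The scale $1$ is good. The \emph{mass} of a set $V$ of sites is $m(V)=\de^2\sum_{x\in V}\rho_x$.

\begin{lem}[Circuits at good scales]\label{l:good}
There is a constant $K\ge100$ such that the following holds if $s$ is good and $S=Ks$.
\begin{enumerate}
\item Under $\P_{A(S,2S)}$, an open circuit surrounds $\La_S$ with probability at least $c$.
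\item If $|x-y|\ge10S$ and $D\supseteq\La_{4S}(x)\cup\La_{4S}(y)$, then
\[
\av{M(\La_S(x))\,M(\La_S(y))}_D\ge cS^2\chi(s)\,\P_D[\La_{2S}(x)\lr\La_{2S}(y)].
\]
\end{enumerate}
Here the required smallness of $\de$ depends on an upper bound for $s$, but not on $D$.
\end{lem}

\begin{proof}
\emph{Step 1.} We first find large clusters. Let $r=s/\kappa$, work under $\P_{\La_{2r}}$, and put
\[
v=\av{M(\La_{2r})^2}=\E\sum_{\mathsf C}m(\mathsf C)^2,
\]
where the sum runs over clusters. Call a cluster \emph{large} if its diameter is at least $\kappa s$.

If the cluster of $z$ is not large, it lies in $\La_{\kappa s}(z)$. Reveal all clusters that meet the complement of this box. By the Markov property, what remains is dominated by $\P_{\La_{\kappa s}(z)}$. Clusters that are not large therefore contribute at most $\de^2|\La_{2r}|\chi(\kappa s)$ to $v$. By \eqref{e:varlower} and the goodness of $s$, this is at most $v/2$.

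Thus $\Sigma=\sum_{\mathsf C\text{ large}}m(\mathsf C)^2$ has mean at least $v/2$. By the inequalities of Jensen and Lebowitz, $\E\Sigma^2\le\av{M(\La_{2r})^4}\le3v^2$. The Paley--Zygmund inequality gives $\Sigma\ge v/4$ with probability at least $1/48$. In particular,
\begin{equation}\label{e:mass}
\P_{\La_{2r}}\big[\text{the large clusters have total mass at least }s\sqrt{\chi(s)}\,\big]\ge1/48.
\end{equation}
This event is increasing.

\medskip\noindent\emph{Step 2.} Let $t$ be a power of $2$ in $[\kappa s/20,\kappa s/10]$. A large cluster crosses, in the short direction, one of a bounded number of $t\times3t$ rectangles. One of these crossings therefore has $\P_{\La_{2r}}$-probability at least $c$.

We use \cite[Theorem~1]{KT}. It provides an increasing homeomorphism $\Psi$ of $[0,1]$ with the following property. For every positively associated bond percolation on the square lattice that is invariant under the lattice symmetries, if a $t\times3t$ rectangle is crossed in the short direction with probability $p$, then it is crossed in the long direction with probability at least $\Psi(p)$.

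To build such a percolation, delete each row and each column of $\de\Z^2$ independently with probability $\de/s$, and sample $\P_V$ independently in each of the remaining rectangles $V$. The result is invariant. It is positively associated by Lemma~\ref{l:mono} and Harris' inequality. With probability at least $c$, no deleted line meets $\La_{2r}$. So the short crossing has probability at least $c$, and the long crossing has probability at least some constant $c'>0$.

For a large constant $K'$, deleted lines enclose the rectangle within distance $K's$ of its centre with probability at least $1-c'/2$. By monotonicity, a $t\times3t$ rectangle centred at $z$ is crossed in the long direction with $\P_{\La_{K's}(z)}$-probability at least $c'/2$.

\medskip\noindent\emph{Step 3.} Take $K\ge10K'+100/\kappa$. A bounded number of long crossings make a circuit in the middle of $A(S,2S)$, so (1) follows from positive association.

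Next, require long crossings of all $t\times3t$ and $3t\times t$ rectangles in $Q_{3S}$ with corners in $t\Z^2$. Their union is connected, surrounds $\La_{2S}$, and meets every large cluster of $\La_{2r}$. Together with \eqref{e:mass}, this shows that the following increasing event has $\P_{\La_{4S}}$-probability at least $c$: some cluster contains a circuit around $\La_{2S}$ and has mass at least $s\sqrt{\chi(s)}$ in $\La_S$.

If the translates of this event occur at $x$ and at $y$, and if $\La_{2S}(x)\lr\La_{2S}(y)$, then the two clusters coincide. The left side of (2) equals $\E_D\sum_{\mathsf C}m(\mathsf C\cap\La_S(x))\,m(\mathsf C\cap\La_S(y))$, so positive association proves (2).
\end{proof}

\subsection{Growth of the susceptibility}

Above a good scale, either the susceptibility keeps growing or the coupling decays exponentially.

\begin{prop}[Growth or decay]\label{p:growth}
There is a constant $c_1>0$ with the following property. Let $s$ be good, $S=Ks$, and let $\la\ge20$ be an integer. If
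\begin{equation}\label{e:slow}
\chi(8\la S)\le c_1\sqrt\la\,\chi(s),
\end{equation}
then $j(S/2,R)\le C\,2^{-R/(8\la S)}$ for $R\ge3\la S$.
\end{prop}

\begin{proof}
Write $j(R)=j(S/2,R)$.

\medskip\noindent\emph{Step 1.} We find $r\in[\la S,2\la S]$ such that
\begin{equation}\label{e:onearm}
j(r)\le Cc_1\la^{-1/2}.
\end{equation}
For each of the $\la$ radii $r=\la S,\ldots,(2\la-1)S$, cut the outer field in the definition of $j(r)$ into pieces supported in boxes $\La_{S/2}(y)$. The centres $y$ are spaced by about $S/2$ along the boundary of $\La_r$. Let $J_{r,y}$ be the coupling between the inner field and the piece at $y$. By \eqref{e:subadd}, $j(r)\le\sum_yJ_{r,y}$.

Apply Proposition~\ref{p:circuits} and Lemma~\ref{l:good} in $D=\La_{4\la S}$. They give
\[
\av{M(\La_S)M(\La_S(y))}_D\ge cS^2\chi(s)\,(J_{r,y}\wedge1).
\]
The boxes $\La_S(y)$ have bounded overlap, so the left sides sum over $r$ and $y$ to at most $CS^2\chi(8\la S)$. For some $r$ we thus have $\sum_y(J_{r,y}\wedge1)\le Cc_1\la^{-1/2}$. If $c_1$ is small, this is less than $1$, and \eqref{e:onearm} follows.

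\medskip\noindent\emph{Step 2.} Consider $A(S/2,R)$ with its inner and outer Ising vertices, which are connected with probability $\tanh j(R)$. By Lemma~\ref{l:apriori}(3), up to an event of probability $o(1)$, all amplitudes at distance more than $3$ from the two boundaries are at most $\Theta$. If $R\ge3\la S$, then \eqref{e:cross} gives $\tanh j(R)\le2j(r)+o(1)\le1/2$. Hence
\begin{equation}\label{e:tanh}
j(R)\le2\tanh j(R)\le1.
\end{equation}

Now let $R\ge7r$. Reveal the cluster of the inner vertex in the graph restricted to $\La_{3r}$, together with its amplitudes. Cover the boundary of $\La_{3r}$ by $C\la$ boxes $\La_{S/4}(y)$, and let $N$ be the number of them that the cluster meets. If it meets the box at $y$, then the disjoint annuli $A(S/2,r)$ and $y+A(S/2,r)$ are both crossed. By \eqref{e:cross} and \eqref{e:onearm},
\[
\E N\le C\la\,j(r)^2+o(1)\le Cc_1^2.
\]

By the Markov property, the conditional probability that the cluster is connected to the outer vertex is at most $J_{D'}(h,k)$. Here $D'$ is the unrevealed domain, $k$ is the outer field, and $h$ is the field that the cluster exerts through edges leaving $\La_{3r}$. With probability $1-o(1)$, the field $h$ is moderate. In that case \eqref{e:subadd} and Corollary~\ref{c:screen} give $J_{D'}(h,k)\le CNj(R-4r)$. Taking expectations and using \eqref{e:tanh}, we find for $c_1$ small that
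\[
j(R)\le\tfrac12j(R-4r)+o(1).
\]
The number of iterations needed is bounded independently of $\de$, so the proposition follows.
\end{proof}

\begin{cor}[Good scales have bounded gaps]\label{c:gaps}
There is a constant $C_1$ such that, if $j(\ell,2\ell)\ge1$ and $s\le\ell/C_1$ is good, then $[10s,C_1s]$ contains a good scale.
\end{cor}

\begin{proof}
Suppose not. Then $\chi(t/\kappa)<10\chi(\kappa t)$ for all $t\in[10s,C_1s]$. Iterating from $t=10s$ and using $10\le\kappa^{-1/3}$, we obtain $\chi(8\la S)\le C\la^{1/3}\chi(s)$ as long as $8\la K\le C_1$. Fix $\la$ so large that this implies \eqref{e:slow}, and then take $C_1$ large.

Cut the inner field of $A(\ell,2\ell)$ into $C\ell/S$ pieces supported in boxes of radius $S/4$. By \eqref{e:subadd}, Corollary~\ref{c:screen} and Proposition~\ref{p:growth},
\[
j(\ell,2\ell)\le C\frac\ell S\,j(S/2,\ell/2)\le C\frac\ell S\,2^{-\ell/(16\la S)}.
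\]
This is less than $1$ when $C_1$ is large enough, a contradiction.
\end{proof}

\subsection{Percolation}

\begin{proof}[Proof of Theorem~\ref{t:annulus}]
We choose, in this order, a small absolute constant $\eps$, a large integer $n$, and then $\ell_0$ and $J_*\ge1$. Suppose that $\ell\ge\ell_0$ and that $j(\ell,2\ell)\ge J_*$ along a sequence $\de\to0$.

\medskip\noindent\emph{Step 1.} Start from the good scale $1$ and apply Corollary~\ref{c:gaps} repeatedly. If $\ell_0$ is large, this gives good scales $s_1,\ldots,s_{2n}$ such that the numbers $S_i=Ks_i$ satisfy
\[
S_1\ge\ell/C_n,\qquad S_{i+1}\ge10S_i,\qquad S_{2n}\le\ell/100,
\]
where $C_n$ depends only on $n$. Cut both fields in $j(\ell,2\ell)$ into pieces supported in boxes of radius $S_1/2$. By \eqref{e:subadd}, there are $x,y\in\La_{2\ell}$ with $|x-y|\ge\ell/2$, and moderate fields $h,k$ supported in $\La_{S_1/2}(x)$ and $\La_{S_1/2}(y)$, such that
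\[
J:=J_D(h,k)\ge cJ_*/C_n^2,\qquad\text{where }D=\La_{3\ell}.
\]

\medskip\noindent\emph{Step 2.} We show that $\La_{2S_n}(x)\lr\La_{2S_n}(y)$ with probability close to one. For $i\le n$, let $q_i$ be the $\P_{D^{S_i}}$-probability that this connection fails. Let $\mathcal S$ be the event of Proposition~\ref{p:circuits} at scale $S_i$, with $i<n$. Given $\mathcal S$, the connection fails with probability at most $2e^{-cJ}$. Given the complement of $\mathcal S$, the configuration in $D^{S_{i+1}}$ dominates $\P_{D^{S_{i+1}}}$, by (M$-$). Hence
\[
q_i\le(1-c)q_{i+1}+2e^{-cJ}.
\]
It follows that $q_1\le(1-c)^{n-1}+2ne^{-cJ}$, and the same bound holds under $\P_D$.

Say that $x$ and $y$ are \emph{linked} if this connection occurs in $D$ and if, for both $z=x$ and $z=y$, an open circuit in $\La_{2S_{2n}}(z)$ surrounds $\La_{2S_n}(z)$. By Lemma~\ref{l:good}(1) at the scales $S_{n+1},\ldots,S_{2n}$ and by (M$-$), each circuit is missing with probability at most $(1-c)^n$. Choosing $n$ and then $J_*$ large, we get
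\[
\P_D[x\text{ and }y\text{ are linked}]\ge1-\eps.
\]

\medskip\noindent\emph{Step 3.} Let $\mathbb G\subseteq\de\Z^2$ be the square lattice generated by $y-x$ and its rotation by a right angle. Define links on the edges of $\mathbb G$ by translating and rotating the event above. The paths of two links that share a vertex $z$ both meet any circuit around $z$ of the required kind, so they belong to the same cluster.

Let $R$ be arbitrarily large, with $\de$ now fixed, and work under $\P_{\La_R}$. By (M$-$), each edge of $\mathbb G$ in $\La_{R/2}$ is linked with conditional probability at least $1-\eps$, given the links at distance more than $20\ell$. In the graph $\mathbb G$, this range is bounded by an absolute constant. By \cite{LSS}, for $\eps$ small, the links dominate a Bernoulli percolation in which the origin lies in an infinite cluster with probability at least $1/2$. With $S=S_{2n}$, we obtain
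\[
\sum_{z\in\mathbb G\cap\La_{R/2},\ z\ne0}\P_{\La_R}[\La_{2S}\lr\La_{2S}(z)]\ge cR/\ell.
\]
Lemma~\ref{l:good}(2) and $\chi(s_{2n})\ge c$ now give $\chi(2R)\ge cR/\ell$.

By Griffiths' inequalities, the susceptibility on $\T_L^\de$ is then at least $cL/\ell$ for all large $L$. Letting $\de\to0$ along our sequence, we get $\chi_L(a)\ge cL/\ell$. This contradicts $a<a_c$.
\end{proof}

\section{The measure on the torus}\label{s:torus}

We now prove Theorems~\ref{t:lsi} and~\ref{t:corr}. For fixed $L$ and $g$, the measure $\nu_{L,g}$ and its moments are continuous in $a$. It is therefore enough to prove the upper bounds for $a\in[a_c-1,a_c)$, with constants that do not depend on $a$. We may take $\ell_0$ to be an integer, with $\ell_0\ge100$.

Fix $a$, $L$ and $g$, and let $\mu$ be the measure on $\T_L^\de$ with field $\de^2g$. Its density with respect to the zero-field measure is bounded in $L^2$ as $\de\to0$. Hence, by Lemma~\ref{l:apriori}(3),
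\begin{equation}\label{e:trunc}
\mu[\max|\ph|>\Theta]=o(1).
\end{equation}
The proof of that lemma shows that this probability is smaller than any power of $\de$.

\subsection{The log-Sobolev inequality}

Bounded volumes are covered by the work of Bauerschmidt and Dagallier.

\begin{lem}[Bounded volumes \cite{BD}]\label{l:BD}
For every $L_0$ there is $C(L_0)<\infty$ such that, for all $L'\le L_0$, $D\subseteq\T^\de_{L'}$ and $h\in\R^D$,
\[
\Ent_{\mu_{D,h}}(F^2)\le C(L_0)\,\de^{-2}\sum_{x\in D}\av{(\dr_{\ph_x}F)^2}_{D,h}.
\]
\end{lem}

\begin{proof}
By \cite[Theorem~2.6]{BD}, the best constant is at most a multiple of
\[
\int_0^\infty\exp\Big(-2\int_0^t\Big(\frac1r-\frac{\bar\chi_r}{r^2}\Big)\d r\Big)\d t,
\]
where $\bar\chi_r=\max_x\av{\ph_xM(D)}_D$ is computed with $a-1/r$ in place of $a$. That proof bounds the covariance in an arbitrary field by \eqref{e:DSS}, so it covers every $h$. By Griffiths' inequalities, $\bar\chi_r$ is largest for the full torus and $a=a_c$. In that case the integral is bounded uniformly in $\de$ in the proof of \cite[Theorem~1.1(i)]{BD}. The hypothesis there is a bound on the susceptibility, which holds on a fixed torus by Lemma~\ref{l:apriori}.
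\end{proof}

To reach large volumes we use a recursion on overlapping blocks, as in \cite{Ces,LS}. A \emph{block} of $\T_L^\de$ is a product of two sets, each of which is an arc or the whole circle. Given a block $B$, choose a direction in which it wraps around the torus if there is one, and otherwise the direction of its longest side. Let $\ell$ be its length in that direction. Let $B_1,B_2\subseteq B$ be two transverse slabs of thickness $\ell/5$, placed antipodally in the first case and at the two ends in the second. Then $B\setminus B_1$ and $B\setminus B_2$ are blocks. We write $\Ent_B$ for the entropy under the conditional law of $\mu$ given $\ph$ outside $B$.

\begin{lem}[Two blocks]\label{l:blocks}
Suppose that $\ell\ge20\ell_0$, and let $f$ take values in a fixed compact subset of $(0,\infty)$. Then
\[
\mu[\Ent_Bf]\le C\,\mu\big[\Ent_{B\setminus B_1}f+\Ent_{B\setminus B_2}f\big]+o(1).
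\]
\end{lem}

\begin{proof}
Let $D=B\setminus(B_1\cup B_2)$ and $\bar h_i=\Theta\,\dr\1_{B_i}$. Put $s=\lfloor\ell/10\rfloor$, and cut $\bar h_1$ into a bounded number of pieces supported in boxes of radius $s-3$ centred on its support. By \eqref{e:subadd}, Corollary~\ref{c:screen} and Theorem~\ref{t:annulus}, we have $J_D(\bar h_1,\bar h_2)\le C$.

Condition on $\ph$ outside $B$. The joint density of $(\ph_{B_1},\ph_{B_2})$ is a product times $\exp F_D(h_0+h_1+h_2)$, where $h_0$ is a fixed field and $h_i=\dr\ph_{B_i}$. On the event $\mathcal B$ that $|\ph|\le\Theta$ on $B_1\cup B_2$, we have $|h_i|\le\bar h_i$. The quantity
\[
F_D(h_0+h_1+h_2)-F_D(h_0+h_1-\bar h_2)-F_D(h_0-\bar h_1+h_2)+F_D(h_0-\bar h_1-\bar h_2)
\]
equals $4J_D^{g'}\big(\frac12(h_1+\bar h_1),\frac12(h_2+\bar h_2)\big)$ for a suitable $g'$. By Proposition~\ref{p:J}, it lies in $[0,C]$. Given $\mathcal B$, the law of $(\ph_{B_1},\ph_{B_2})$ thus has a density between $1/C$ and $C$ with respect to a product measure.

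For any random variable $\eta$, we have the variational formula
\begin{equation}\label{e:varent}
\E\Ent(f\mid\eta)=\inf_{u}\E\big[f\log(f/u(\eta))-f+u(\eta)\big],
\end{equation}
where $u$ may be restricted to take values between $\inf f$ and $\sup f$. Work conditionally on $\mathcal B$, and let $\bar f=\E[f\mid\ph_{B_1},\ph_{B_2}]$. Tensorisation of entropy for the product measure and \eqref{e:varent} give
\[
\Ent\bar f\le C\sum_{i=1,2}\E\Ent(\bar f\mid\ph_{B_i})\le C\sum_{i=1,2}\E\Ent(f\mid\ph_{B_i}).
\]
Moreover, $\Ent f-\Ent\bar f=\E\Ent(f\mid\ph_{B_1},\ph_{B_2})\le\E\Ent(f\mid\ph_{B_1})$. By \eqref{e:varent}, removing the conditioning on $\mathcal B$ changes each term by at most a constant, depending on the range of $f$, times the probability of $\mathcal B^c$. Averaging over $\ph$ outside $B$ and using \eqref{e:trunc} completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:lsi}]
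It suffices to consider cylinder functions $F$ that are bounded away from $0$. Apply Lemma~\ref{l:blocks} to $f=F^2$ repeatedly, starting from the whole torus. After two rounds no block wraps around, and after $C\log L$ rounds all sides are shorter than $20\ell_0$. Each round at most doubles the number of blocks and costs a constant factor. Lemma~\ref{l:BD} applies to the final blocks, so
\[
\Ent_\mu(F^2)\le L^C\de^{-2}\sum_x\mu\big[(\dr_{\ph_x}F)^2\big]+o(1).
\]
Letting $\de\to0$ gives $\Gamma_L(g)\le L^C$.
\end{proof}

\subsection{Correlations}

\begin{prop}[Influence of a distant field]\label{p:influence}
Let $g\ge0$ vanish on $Q_R$, where $1\le R\le L/4$. If $f$ is smooth and supported in $Q_2$, with $0\le f\le1$, then
\[
\nu_{L,g}[X(f)]\le CR^{-c}\qquad\text{whenever }R\ge100\ell_0.
\]
The constants do not depend on $g$.
\end{prop}

\begin{proof}
Represent the field by an Ising vertex $o$, so that $\mu[\ph_x]=\E[\rho_x;\,x\lr o]$. For $x\in\La_2$, the connection requires that $x$ be joined to the complement of $V=\La_4(x)$. It also requires crossings of the annuli $x+A(4^i\ell_0,2\cdot4^i\ell_0)$ contained in $\La_{R-1}$. There are at least $c\log R$ of them.

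By \eqref{e:trunc}, at the cost of an error $o(1)$, we may restrict to the event that the amplitudes adjacent to $V$ and to these annuli are at most $\Theta$. By (M$+$) and Lemma~\ref{l:apriori}(2), the conditional expectation of $\rho_x\1_{\{x\lr V^c\}}$ given the configuration off $V$ is at most $C$. By \eqref{e:cross} and Theorem~\ref{t:annulus}, each annulus in turn contributes a factor at most $1-c$. Hence $\mu[\ph_x]\le CR^{-c}+o(1)$, and we let $\de\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:corr} and of the lower bound in Theorem~\ref{t:lsi}]
Take $g=0$. We have $\mu[\ph_x\ph_y]=\E[\rho_x\rho_y;\,x\lr y]$. Repeat the last proof, with a box $V$ at each of the two points. For large $|x-y|$, this gives $\mu[\ph_x\ph_y]\le C|x-y|^{-c}+o(1)$. Bounded distances are covered by Lemma~\ref{l:apriori}(1). This proves the upper bound in Theorem~\ref{t:corr}.

If we use a single annulus instead, the same argument gives, for every $a\in[a_c-1,a_c]$ and $|x-y|\ge4K$,
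\begin{equation}\label{e:twopoint}
\mu[\ph_x\ph_y]\le Cj(K/2,|x-y|/2)+o(1).
\end{equation}

Now let $a=a_c$. Suppose that $\chi_L(a_c)<c_2\sqrt L$ for some $L\ge640K$, where $c_2$ is a small constant. For small $\de$, we then have $\chi(L/4)\le c_2\sqrt L$. Since $\chi(1)\ge c$, condition \eqref{e:slow} holds with $s=1$ and $\la=\lfloor L/(32K)\rfloor$. Proposition~\ref{p:growth}, \eqref{e:twopoint} and Lemma~\ref{l:apriori}(1) now show that $\sup_{L'}\chi_{L'}(a_c)<\infty$.

On the other hand, Lebowitz's inequality gives
\[
\frac{\d}{\d a}\av{\ph_x\ph_y}\le\de^2\sum_z\av{\ph_x\ph_z}\av{\ph_z\ph_y}.
\]
Hence $1/\chi_{L'}(a)$ is $1$-Lipschitz in $a$, on the lattice and so in the limit. The susceptibility would thus remain bounded slightly above $a_c$, which is impossible. We conclude that $\chi_L(a_c)\ge c\sqrt L$.

Finally, the log-Sobolev inequality implies the Poincar\'e inequality with the same constant. Testing the latter on $X(\1)$ gives $\Gamma_L(0)\ge\chi_L(a_c)$.
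\end{proof}

\section{Relaxation in the plane}\label{s:plane}

We prove Theorem~\ref{t:main} by trapping every solution in the plane between two solutions on a torus, which are held apart by strong fields far from the origin. This is where the uniformity in $g$ in Theorem~\ref{t:lsi} and Proposition~\ref{p:influence} is needed.

Consider \eqref{e:X}, on the plane or on $\T_L$, with a bounded field $g$ added to the right side. If $g$ is smooth and independent of time, the solution on $\T_L$ is the reversible diffusion associated with the closure of the form $\nu_{L,g}[\|\mathrm DF\|^2]$. For $g=0$ this is proved in \cite{RZZ}, and the general case is its Girsanov transform by $e^{X(g)/2}$ \cite{Ebe}. Consequently, the relative entropy with respect to $\nu_{L,g}$ decays at rate at least $2/\Gamma_L(g)$.

Let $Z$ be the convolution of $\sqrt2\xi$ with a heat kernel truncated smoothly to $[0,1]\times Q_1$, the noise being extended to negative times. As in \cite{DD,MW}, the remainder $Y=X-Z$ is locally $C^{3/2}$ in space at positive times, and
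\begin{equation}\label{e:Y}
(\dr_t-\Delta)Y=-Y^3+\zeta_0+\zeta_1Y+\zeta_2Y^2+g.
\end{equation}
The coefficients $\zeta_i$ are built from the Wick powers of $Z$ and the smooth truncation error. They are stationary and depend only on the noise within bounded distance.

Fix $\alpha=1/100$. On a space-time region, let $[\zeta]$ be the largest $C^{-\alpha}$ norm of the $\zeta_i$, localised at unit scale around a point of the region. On a unit cylinder, $[\zeta]$ has moments of all orders \cite[Section~5]{MW}.

The first part of the next lemma is a crude form of the localisation bound of Moinat and Weber \cite{MoW}. We give a proof by the rescaling method of \cite{PQS}, because it also yields the second part.

\begin{lem}[Local bounds]\label{l:local}
Let $N\ge1$. Let $Y$ solve \eqref{e:Y} on $(t-1,t]\times Q_3(x)$, and suppose that $[\zeta]\le\sqrt N$ and $|g|\le N^3$ there. Then $|Y_t|\le CN$ and $|\nabla Y_t|\le CN^2$ on $Q_2(x)$. If moreover $g\equiv N^3$ and $N\ge C$, then $Y_t(x)\ge N/2$.
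\end{lem}

\begin{proof}
For $N'\ge N$, rescale around a point $(t_0,x_0)$ by setting
\[
u(s,y)=Y(t_0+s/N'^2,\ x_0+y/N')/N'.
\]
Then $u$ solves an equation of the form \eqref{e:Y}, with a field bounded by $(N/N')^3$ and coefficients of norm at most $CN'^{\alpha-1/2}$. Where $u$ is bounded, the right side has local $C^{-\alpha}$ norm at most $C(1+\|u\|_{C^{2\alpha}})$. Interior Schauder estimates and interpolation then bound the parabolic $C^{3/2}$ norm of $u$ on smaller cylinders.

Suppose that there is a sequence of examples in which $|Y|\ge n^2N$ at some point of $[t-\frac12,t]\times Q_{5/2}(x)$, with $n\to\infty$. If $|Y|$ exceeds twice its value at that point somewhere in the backward cylinder of radius $n/|Y|$, move there and repeat. The total displacement is at most $2/n$, so the process stops. Rescale at the final point with $N'=|Y|$. A subsequence converges to a bounded solution of $\dr_su=\Delta u-u^3$ on $(-\infty,0]\times\R^2$ with $|u(0,0)|=1$. Comparison with spatially constant solutions shows that there is no such solution.

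This proves the bound on $Y$. Rescaling with $N'=N$ gives the bound on $\nabla Y$. If $g\equiv N^3$ and $N\to\infty$, the same rescaling produces in the limit a bounded solution of $\dr_su=\Delta u-u^3+1$ on $(-\infty,0]\times\R^2$. By comparison again, $u\equiv1$. The last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:local}, we may assume that $t$ is large. We may also take $x=0$. By Theorem~\ref{t:lsi}, we can choose $L\in[t^c,t]$ such that $\sup_g\Gamma_L(g)\le\sqrt t$.

\medskip\noindent\emph{Step 1.} We construct the two barriers. Drive the equation on $\T_L$ by the periodic extension of the restriction of $\xi$ to $Q_{L/2}$. Then $Z$ and the $\zeta_i$ agree with those of the plane in a neighbourhood of $Q_{L/3}$.

Let $g$ be smooth on $\T_L$, with $0\le g\le t^9$, such that $g=0$ on $Q_{L/8}$ and $g=t^9$ outside $Q_{L/6}$. Let $X^+$ be the solution on $\T_L$ started from an independent sample of $\nu_{L,g}$, with the constant field $t^9$ during $[0,1]$ and the field $g$ afterwards. Define $X^-$ in the same way, with all fields reversed.

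\medskip\noindent\emph{Step 2.} Let $\Omega$ be the event that $[\zeta]\le t$ on $[0,t]\times Q_{L/3}$. Its complement has probability at most $Ct^{-10}$. We claim that, on $\Omega$,
\begin{equation}\label{e:trap}
X^-\le X,X'\le X^+\qquad\text{on }[1,t]\times Q_{L/4}.
\end{equation}
On the parabolic boundary of this cylinder, Lemma~\ref{l:local} with $N=t^2$ gives $|Y|\le Ct^2$. With $N=t^3$, it gives $Y^+\ge t^3/2$. So $w=Y-Y^+$ is negative there.

Inside the cylinder, $(\dr_t-\Delta)w=Vw-g$, where $V$ is bounded in time with values in $C^{-\alpha}$. Let $\theta$ be a bounded solution of $(\dr_t-\Delta)\theta=V$ near the cylinder, with bounded gradient. Then $\tilde w=e^{-\theta}w$ satisfies
\[
(\dr_t-\Delta)\tilde w\le2\nabla\theta\cdot\nabla\tilde w+|\nabla\theta|^2\tilde w.
\]
The maximum principle gives $w\le0$. The other inequalities in \eqref{e:trap} are proved in the same way.

\medskip\noindent\emph{Step 3.} By Girsanov's theorem, the law of $X_1^+$ has relative entropy at most $t^{18}L^2$ with respect to $\nu_{L,g}$. At time $t$, this entropy is at most $t^{20}e^{-\sqrt t}$.

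Let $f$ be smooth, with $\1_{Q_1}\le f\le\1_{Q_2}$. By Lemma~\ref{l:local} with $N=t^3+[\zeta]^2$, the $L^2$ norm of $X_t^+(f)$ is at most $Ct^3$. The same holds for $X(f)$ under $\nu_{L,g}$. Pinsker's inequality and Proposition~\ref{p:influence} now give
\[
\E X_t^+(f)\le\nu_{L,g}[X(f)]+Ct^{-1}\le Ct^{-c}.
\]
By symmetry, $\E X_t^-(f)=-\E X^+_t(f)$. Using \eqref{e:trap} on $\Omega$ and the Cauchy--Schwarz inequality on its complement, we obtain
\[
\E\int_{Q_1}|X_t-X_t'|\le2\,\E X_t^+(f)+Ct^3\,\P[\Omega^c]^{1/2}\le Ct^{-c}.
\]

By Lemma~\ref{l:local}, the Lipschitz norm of $X_t-X_t'$ on $Q_1$ has moments bounded uniformly in $t$. Interpolation turns the last bound into the stated estimate, with a smaller $c$. Starting $X$ and $X'$ from two invariant measures shows that these measures coincide. An invariant measure exists, as recalled after Theorem~\ref{t:corr}.
\end{proof}

\appendix
\section{A priori bounds on the lattice}\label{s:app}

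We prove Lemma~\ref{l:apriori} by a weighted energy estimate of the type used in \cite{MW}, applied to a stationary coupling as in \cite{GH}.

\begin{proof}[Proof of Lemma~\ref{l:apriori}]
By Griffiths' inequalities, we may assume that $D=\T_L^\de$. In this proof, $\int$ denotes $\de^2\sum$, $\nabla$ is the difference quotient, and $\Delta=\de^{-2}\mathsf L$.

\medskip\noindent\emph{Step 1.} Let $h$ be a moderate field vanishing on $\La_1$. Consider the equations
\[
\dr_t\ph=\Delta\ph-\ph^3+b\ph+\de^{-2}h+\sqrt2\xi,\qquad\dr_tZ=(\Delta-1)Z+\sqrt2\xi,
\]
driven by the same lattice white noise. Averaging in time gives a jointly stationary solution in which $\ph$ has law $\mu_{D,h}$ and $Z$ is the free field. The difference $Y=\ph-Z$ satisfies \eqref{e:Y} with $g=\de^{-2}h$ and
\[
\zeta_2=-3Z,\qquad\zeta_1=a-3(Z^2-c_\de),\qquad\zeta_0=(a+1)Z-(Z^3-3c_\de Z).
\]

Let $\theta=\de+(1-|x|)_+$, $w=\theta^4$, and $\mathcal E=1+\int w(|\nabla Y|^2+Y^4)$. We claim that
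\begin{equation}\label{e:energy}
\E\,\mathcal E\le C.
\end{equation}
Test the equation against $wY$ and take expectations. The time derivative disappears by stationarity. The values of $\theta$ at neighbouring sites differ by a factor at most $2$, and $|\nabla\theta|\le1$. The term involving $\nabla w$ is therefore at most $\frac12\int w|\nabla Y|^2+C\int_{\La_2}\theta^2Y^2$, and the last integral is at most $C\mathcal E^{1/2}$.

Let $B$ be the set of sites in $[-2,2)^2$. The field term, and the parts of the noise terms outside $B$, are supported where $w=\de^4$. By Young's inequality, their expectation is at most
\[
\tfrac14\E\,\mathcal E+CL^2\de^4\big((\de^{-2}\Theta)^{4/3}+c_\de^2\big)=\tfrac14\E\,\mathcal E+o(1).
\]

It remains to bound $\int_Bf\zeta_i$ for $f=wY^{i+1}$. By H\"older's inequality, $\|f\|_{L^1(B)}\le C\mathcal E^{3/4}$ and $\|\nabla f\|_{L^1(B)}\le C\mathcal E$. Let $E_n$ denote averaging over dyadic squares of side $2^{-n}\ge\de$. Then
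\[
\|E_nf-E_{n-1}f\|_{L^1(B)}\le C\min\big(\mathcal E^{3/4},2^{-n}\mathcal E\big).
\]
Pairing these differences with $E_n\zeta_i$ and summing over $n$ gives
\begin{equation}\label{e:dual}
\Big|\int_Bf\zeta_i\Big|\le C\,\Xi\,\mathcal E^{7/8},\qquad\Xi=\max_{i,n}2^{-n/2}\|E_n\zeta_i\|_{L^\infty(B)}.
\end{equation}
The covariance of $Z$ has a logarithmic singularity, and $\E Z_x^2=c_\de+O(1)$. By Wick's formula and hypercontractivity, each value of $E_n\zeta_i$ has $L^8$ norm at most $C(1+n)^{3/2}$. Thus $\E\,\Xi^8\le C\sum_n4^n2^{-4n}(1+n)^{12}\le C$. Young's inequality now yields \eqref{e:energy}.

\medskip\noindent\emph{Step 2.} Take $h=0$. By \eqref{e:energy} and \eqref{e:dual},
\[
\E\int_Bw(\ph^2-c_\de)=\E\int_Bw\big(Z^2-c_\de+2ZY+Y^2\big)\le C,
\]
where \eqref{e:dual} is applied to the pair $wY$, $\zeta_2$. Translation invariance gives $\av{\ph_x^2}\le c_\de+C$. For $\de\le s\le1/2$, the second moment of $\int_{\La_s}Z$ is at most $Cs^4\log(1/s)$. That of $\int_{\La_s}Y$ is at most $Cs^3$, by H\"older's inequality. This proves (1).

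Next, let $\bar h=4\Theta\1_{\La_1^c}$. Since $Z$ is centred, \eqref{e:energy} gives $\int_{\La_{1/2}}\av\ph_{D,\bar h}\le C$. Let $h$ be moderate and vanish on $\La_2(x)$. For each $y\in\La_{1/2}$, we have $h\le\bar h(\cdot-x+y)$, so $\av{\ph_x}_{D,h}\le\av{\ph_y}_{D,\bar h}$. Averaging over $y$ proves (2).

Finally, return to a general domain $D$. By \eqref{e:DSS}, (1) and (2), at such a site $x$,
\[
\log\av{e^{u\ph_x}}_{D,h}\le C|u|+\tfrac12(c_\de+C)u^2\qquad(u\in\R).
\]
Hence $|\ph_x|>\Theta$ has probability at most $2\exp(-c\Theta^2/c_\de)$, and a union bound proves (3).
\end{proof}

\end{document}
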